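# Duality Properties of Arithmetic Groups over Global Function Fields

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is about the cohomology with group ring coefficients of groups such as
$$
\mathrm{SL}_{n+1}(\mathbb F_q[t])\qquad\text{and}\qquad \mathrm{SL}_{n+1}(\mathbb F_q[t,t^{-1}]).
$$
We show that it is concentrated in a single degree, which is $n$ for the first group and $2n$ for the second, and we deduce a duality between homology and cohomology.

The groups $H^i(\Gamma;\mathbb Z\Gamma)$ describe a group $\Gamma$ near infinity. The zeroth vanishes if and only if $\Gamma$ is infinite. For an infinite, finitely generated group, the first vanishes if and only if there is just one end. Bieri and Eckmann [BE73] found out what happens when only one of them survives. If $\Gamma$ is of type $FP$, if $H^i(\Gamma;\mathbb Z\Gamma)=0$ for $i\neq d$, and if $D=H^d(\Gamma;\mathbb Z\Gamma)$ is torsion-free, then
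$$
H^{d-i}(\Gamma;V)\cong H_i(\Gamma;D\otimes V)
$$
for every module $V$. Such a group is called a *duality group*.

Borel and Serre [BS73, BS76] proved that $S$-arithmetic subgroups of semisimple groups over number fields are virtually duality groups. The same is true of mapping class groups, by Harer [Har86], and of $\operatorname{Out}(F_n)$, by Bestvina and Feighn [BF00]. Each of these proofs produces a contractible space with a proper and cocompact action and determines its compactly supported cohomology.

Now let $k$ be a global function field of characteristic $p$ and let $S$ be a finite, non-empty set of places. Let $\mathbf G$ be a connected, noncommutative, absolutely almost simple $k$-group. A subgroup $\Gamma\le\mathbf G(k)$ is *$S$-arithmetic* if it is commensurable with $\mathbf G(\mathcal O_S)$. It acts properly on a Euclidean building $X$ of dimension
$$
d=\sum_{s\in S}\operatorname{rank}_{k_s}\mathbf G .
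$$
If $\mathbf G$ is $k$-anisotropic, the action is cocompact and $\Gamma$ is again virtually a duality group [BS76]. If $\mathbf G$ is $k$-isotropic, two things go wrong. Every subgroup of finite index has $p$-torsion. Moreover, $\Gamma$ is not of type $FP_d$, by Bux and Wortman [BW07], although it is of type $F_{d-1}$ by the Rank Theorem of Bux, Köhl and Witzel [BKW13].

Studenmund and Wortman [SW18] proposed that the rest of the theorem of Borel and Serre survives. For a commutative ring $R$, they call $\Gamma$ an *$R$-semiduality group of dimension $d$* if

1. $\operatorname{cd}_R\Gamma\le d$,
2. $\Gamma$ is of type $FP_{d-1}$ over $R$,
3. $H^i(\Gamma;R\Gamma)=0$ for $i\ne d$, and
4. the *dualizing module* $H^d(\Gamma;R\Gamma)$ is flat over $R$.

Their conjecture [SW18, Conjecture 2] concerns a subgroup of finite index in $\mathbf G(\mathcal O_S)$ all of whose torsion elements have $p$-power order. It predicts that this group is a $\mathbb Z[1/p]$-semiduality group of dimension $d$, and that $\mathbf G(k)$ acts on its dualizing module. The first two conditions are known, so the problem lies in the last two. We prove the conjecture in the following stronger form.

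**Main Theorem.** *Let $\mathbf G$ be $k$-isotropic, let $\Gamma\le \mathbf G(k)$ be $S$-arithmetic, and let $R$ be a commutative Noetherian ring.*

1. *For every free $R\Gamma$-module $F$ and every $i\ne d$ we have $H^i(\Gamma;F)=0$.*
2. *The module $D=H^d(\Gamma;R\Gamma)$ is flat over $R$, and the action of $\Gamma$ on it extends to $\mathbf G(k)$.*
3. *The module $D$ contains $H^d_c(X;R)$ and is a completion of it: $D=\varprojlim H^d_c(X_r;R)$, where $(X_r)$ exhausts $X$ by $\Gamma$-cocompact subcomplexes.*

*In particular, if the orders of the finite subgroups of $\Gamma$ are invertible in $R$, then $\Gamma$ is an $R$-semiduality group of dimension $d$.*

The theorem is proved in Section 2.6. Studenmund and Wortman established their conjecture when all local ranks are $1$, that is, when $X$ is a product of trees. To our knowledge no case with a local rank of at least $2$ was known. Note that the three numbered statements hold for $R=\mathbb Z$ and need no assumption on torsion.

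The proof starts from the idea with which Witzel [Wit11] determined the finiteness lengths of $\mathbf G(\mathbb F_q[t])$ and $\mathbf G(\mathbb F_q[t,t^{-1}])$, and which [BKW13] carries over to all $S$-arithmetic groups. He uses a metric height function on $X$ which, high up, looks locally like a Busemann function. The center of this Busemann function, the asymptotic gradient, has a non-zero component in every irreducible factor of $X$ [Wit11, Sections 2.3, 2.5, 2.6 and 3.1]. So the directions of descent are the directions far from the gradient. They form a hemisphere complex, which is highly connected by a theorem of Schulz [Sch13].

To understand $\Gamma$ near infinity we have to control two functions at once: the height should go down while the distance from a base point goes up. In a link this leads to an intersection of two hemisphere complexes in a finite building, and Schulz's theorem does not cover such intersections. We therefore look for descending directions in the building at infinity. That building is defined over infinite fields, so finitely many gradients can be avoided simultaneously. The price is that a direction may start to descend only after a while, and a compactness argument bounds this delay. The outcome is a self-map of the $(d-1)$-skeleton of $X$ that has bounded displacement and moves points down and out. Iterating it contracts a cochain complex that computes $H^*(\Gamma;\mathbb Z\Gamma)$.

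Several other ingredients have a history. Complexes of opposite chambers entered the subject through Abramenko [Abr96]. Mapping simplices to the building at infinity, by repeatedly choosing a chamber opposite all earlier ones, is a technique used by Young [You14] and Leuzinger–Young [LY21] for filling problems. Our height function comes from Harder's reduction theory [Har69], as does that of [BKW13], and it resembles the functions of Eskin and Margulis [EM04]. Iterating a chain map that is homotopic to the identity and raises a valuation goes back to Bieri and Renz [BR88].

The appendices contain two consequences. Semiduality by itself gives duality isomorphisms only under finiteness assumptions on the coefficient module [SW18, Proposition 1]. In Appendix A we remove these assumptions by completing the tensor product.

**Duality Theorem.** *Assume in addition that the orders of the finite subgroups of $\Gamma$ are invertible in $R$. For every $R\Gamma$-module $V$ with free resolution $F_*$, and every $i$, there is a natural isomorphism $H^{d-i}(\Gamma;V)\cong H_i(D\mathbin{\hat\otimes}F_*)$.*

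Appendix B treats the homotopical counterpart of the Main Theorem.

**Corollary.** *If $d\ge2$, then $\Gamma$ is $(d-2)$-connected at infinity. In particular, $\Gamma$ is simply connected at infinity whenever it is finitely presented.*

## Chapter 1. Basic Definitions and Properties

This chapter fixes notation and collects known material. Throughout, $k$, $S$, $\mathbf G$ and $d$ are as in the Main Theorem. Absolute values $|\cdot|_s$ are normalized so that the product formula holds.

We choose a maximal $k$-split torus $\mathbf T$ and a minimal $k$-parabolic subgroup $\mathbf P\supseteq\mathbf T$. For each $s\in S$ we choose a maximal $k_s$-split torus $\mathbf T_s$ and a minimal $k_s$-parabolic subgroup $\mathbf B_s$ with
$$
\mathbf T\subseteq\mathbf T_s\subseteq\mathbf B_s\subseteq\mathbf P .
$$
The unipotent radicals of $\mathbf P$ and $\mathbf B_s$ are denoted $\mathbf U$ and $\mathbf U_s$. They determine positive roots for $\mathbf T$ and $\mathbf T_s$. All these relative root systems are non-empty and irreducible, because $\mathbf G$ is $k$-isotropic and absolutely almost simple.

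### 1.1 Buildings

Put $G=\prod_{s\in S}\mathbf G(k_s)$ and $B=\prod_{s\in S}\mathbf B_s(k_s)$. Let $Z\le B$ be the product of the groups of $k_s$-points of the centralizers of the $\mathbf T_s$. The space
$$
\mathbb E=\bigoplus_{s\in S}X_*(\mathbf T_s)\otimes\mathbb R
$$
carries an action of the product $W$ of the relative Weyl groups, and an invariant scalar product. We denote elements of Weyl groups and their representatives by the same letters, and $w_0$ is the longest element. Let $\mathbb E^+$ be the closed cone on which all positive roots are non-negative. A linear form on $\mathbb E$ is *positive* if it is positive on $\mathbb E^+\setminus\{0\}$.

There is a homomorphism $\nu\colon B\to\mathbb E$ such that $\langle\chi,\nu(b)_s\rangle=\log|\chi(b_s)|_s$ for every $k_s$-character $\chi$ of $\mathbf B_s$. Let $X$ be the product of the Bruhat–Tits buildings of the groups $\mathbf G(k_s)$. References for the following are [Tit79, §§1–2] and [AB08, Chapter 11].

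**Fact 1.1.1.**

1. *The building $X$ is a locally finite CAT(0) complex of dimension $d$. The group $G$ acts on it continuously, properly and cocompactly by cellular isometries, and transitively on apartments.*
2. *The boundary $X^\infty$ is the join of the Tits buildings of the $\mathbf G(k_s)$. It is a thick spherical building of dimension $d-1$. Its set of chambers is the compact space $\mathcal C=G/B$, and $G$ is transitive on ordered pairs of opposite chambers. Opposite chambers $c,e$ lie in the boundary of a unique apartment $\Sigma(c,e)$ of $X$.*
3. *Let $c_0$ be the chamber fixed by $B$. The apartment $\Sigma_0=\Sigma(c_0,w_0c_0)$ is an affine space over $\mathbb E$, in which the cones $\mathbb E^+$ and $-\mathbb E^+$ point to $c_0$ and $w_0c_0$. The stabilizer of $(c_0,w_0c_0)$ is $Z$. It acts cocompactly on $\Sigma_0$ by translations.*
4. *The retraction $\rho\colon X\to\Sigma_0$ centered at $c_0$ is $1$-Lipschitz and satisfies $\rho(bx)=\rho(x)+\nu(b)$ for $b\in B$.*

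We triangulate $X$ by barycentric subdivision and scale the metric so that simplices have diameter at most $1$. The $(d-1)$-skeleton of this triangulation is denoted $Y$. We fix a base point $o\in X$, a constant $L_0$, and for every $x\in X$ an element $g_x\in G$ with $\operatorname{dist}(g_xo,x)\le L_0$.

The *vector-valued Busemann function* of a chamber $c=gc_0$ is
$$
\beta_c(x,y)=\rho(g^{-1}y)-\rho(g^{-1}x)\in\mathbb E .
$$
It is well defined by Fact 1.1.1 (4), and it satisfies
$$
\beta_c(x,y)+\beta_c(y,z)=\beta_c(x,z),\qquad \|\beta_c(x,y)\|\le\operatorname{dist}(x,y).
$$
We call chambers $c$ and $e$ *$Q$-opposite at $x$* if they are opposite and $\operatorname{dist}(x,\Sigma(c,e))\le Q$. Chambers are taken to be closed.

**Observation 1.1.2.** *Let $c$ and $e$ be $Q$-opposite at $x$, let $\xi\in e$, and let $y$ be the point of the ray $[x,\xi)$ at distance $t$ from $x$. Then there is a unit vector $u\in\mathbb E^+$ with $\|\beta_c(x,y)+tu\|\le2Q$.*

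*Proof.* We may assume that $(c,e)=(c_0,w_0c_0)$. Choose $x'\in\Sigma_0$ within $Q$ of $x$. The ray $[x',\xi)$ has the form $t\mapsto x'-tu$ for a unit vector $u\in\mathbb E^+$. The distance between asymptotic rays does not increase, so $y$ is within $Q$ of $x'-tu$. Now apply $\rho$. ∎

Opposition is an algebraic condition, by the relative Bruhat decomposition [Bor91, 18.3 and §21]. In the next statement $c_0$ and $w_0$ refer to a single place $s\in S$.

**Fact 1.1.3.** *The set $\mathbf\Omega_s=\mathbf U_sw_0\mathbf B_s$ is Zariski open in $\mathbf G$, and $(u,b)\mapsto uw_0b$ is a $k_s$-isomorphism $\mathbf U_s\times\mathbf B_s\to\mathbf\Omega_s$. Chambers $gc_0$ and $g'c_0$ are opposite if and only if $g^{-1}g'\in\mathbf\Omega_s$. The chambers at Weyl distance $w$ from $c_0$ are the $uwc_0$ with $u\in\mathbf U_s(k_s)$. The group $\mathbf G(k_s)$ is Zariski dense in $\mathbf G$.*

In particular, the set $\mathrm{Op}\subseteq\mathcal C\times\mathcal C$ of opposite pairs is open. We define $\theta\colon \mathrm{Op}\to\mathbb R$ and, for $w\in W$, maps $\pi_w\colon\mathrm{Op}\to\mathcal C$ by
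$$
\theta(c,e)=\operatorname{dist}(o,\Sigma(c,e)),\qquad \pi_w(gc_0,gw_0c_0)=gwc_0 .
$$
The $\pi_w(c,e)$ are the chambers of $\Sigma(c,e)^\infty$.

**Observation 1.1.4.** *The maps $\theta$ and $\pi_w$ are continuous, and the sublevel sets of $\theta$ are compact.*

*Proof.* The $\sigma$-compact group $G$ acts transitively on the locally compact space $\mathrm{Op}$, so the orbit map $g\mapsto(gc_0,gw_0c_0)$ is open. Its compositions with $\theta$ and $\pi_w$ are continuous, which gives the first claim. If $\operatorname{dist}(o,g\Sigma_0)\le Q$, then after multiplying $g$ on the right by an element of $Z$, the distance from $o$ to $go$ is bounded in terms of $Q$. Such elements $g$ lie in a compact set. ∎

### 1.2 Reduction Theory

Let $\mathbb A$ be the ring of adeles of $k$ and let $|\cdot|$ be the idele norm. We write $\mathbf G(\mathbb A)=G\times\mathbf G(\mathbb A^S)$, identify $G$ with the first factor, and embed $\mathbf G(k)$ diagonally. There is a compact open subgroup $K^S\le\mathbf G(\mathbb A^S)$ such that $\mathbf G(\mathcal O_S)$ consists of the elements of $\mathbf G(k)$ whose second component lies in $K^S$.

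Let $\Delta$ be the set of simple roots of $\mathbf T$, and put
$$
T^+=\{a\in\mathbf T(\mathbb A)\mid |\alpha(a)|\ge1\text{ for all }\alpha\in\Delta\}.
$$
From reduction theory we need only the existence of Siegel sets. This is due to Harder [Har69]; see also [Spr94] and [MW95, I.2.1].

**Fact 1.2.1.** *There is a compact set $K_0\subseteq\mathbf G(\mathbb A)$ such that $\mathbf G(\mathbb A)=\mathbf G(k)\,\mathbf U(\mathbb A)\,T^+K_0$.*

The usual formulation has a compact subset of $\mathbf P(\mathbb A)$ in place of $\mathbf U(\mathbb A)$, and some positive lower bound for the $|\alpha(a)|$ in place of $1$. The Levi component of that compact set commutes with $a$ and can be absorbed in $K_0$. So can a fixed element of $\mathbf T(\mathbb A)$ that shifts the lower bound to $1$.

We will also use that $\mathbf U(k)\backslash\mathbf U(\mathbb A)$ is compact. Finally, a subset of $\mathbf T(\mathbb A)$ on which all $\log|\alpha|$, $\alpha\in\Delta$, are bounded is relatively compact modulo $\mathbf T(k)$. This holds because $\Delta$ spans $X^*(\mathbf T)\otimes\mathbb Q$ and the group of idele classes of norm one is compact.

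### 1.3 Cohomology with Group Ring Coefficients

Let $\Gamma\le G$ be discrete. It acts on $X$ with finite stabilizers. For $r\in\mathbb N$, let $X_r$ be the union of the closed simplices that meet the closed $r$-neighborhood of $\Gamma o$. These subcomplexes are $\Gamma$-cocompact and exhaust $X$. A subset of $X$ is *$\Gamma$-bounded* if it lies in some $X_r$. Commensurable groups have the same bounded sets.

For an abelian group $M$, let
$$
\hat C^*(M)=\varprojlim_r C_c^*(X_r;M).
$$
This is the complex of those simplicial cochains on $X$ that are non-zero on only finitely many simplices of each $\Gamma$-bounded set. It is equivalent to require this for each $\Gamma$-orbit of simplices. Thus $\hat C^i(M)$ is a product of direct sums of copies of $M$.

**Lemma 1.3.1.** *There is a natural isomorphism $H^*(\Gamma;\mathbb Z\Gamma\otimes M)\cong H^*(\hat C^*(M))$. It identifies the action given by right multiplication on $\mathbb Z\Gamma$ with the action of $\Gamma$ on cochains.*

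*Proof.* Taking the coefficient of $1\in\Gamma$ is an isomorphism
$$
\operatorname{Hom}_\Gamma(C_*(X),\mathbb Z\Gamma\otimes M)\to\hat C^*(M).
$$
Its inverse sends $z$ to $\sigma\mapsto\sum_\gamma\gamma\otimes z(\gamma^{-1}\sigma)$, and it respects the two actions; compare [Bro82, VIII.7.4]. Over a finite subgroup, $\mathbb Z\Gamma\otimes M$ is an induced module and hence has no higher cohomology. So the equivariant cohomology spectral sequence of the contractible complex $X$ is concentrated in one row, and that row is the complex above. ∎

The same map identifies $\operatorname{Hom}_\Gamma(C_*(X_r),\mathbb Z\Gamma\otimes M)$ with $C^*_c(X_r;M)$.

## Chapter 2. Semiduality of $\mathbf G(\mathcal O_S)$

Arithmetic enters the proof only through the existence of a suitable height function, so we first say what we need from it.

Let $\Lambda$ be a finite, non-empty set of positive linear forms on $\mathbb E$, and let $\kappa\ge1$. Let $f\colon X\to\mathbb R$ be a function. A chamber $c$ of $X^\infty$ is a *gradient chamber of radius $L$* for $f$ at $x$ if
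$$
f(y)-f(x)\le\max_{\lambda\in\Lambda}\lambda(\beta_c(x,y))+\kappa\qquad\text{whenever }\operatorname{dist}(x,y)\le L .
$$
The chamber takes over the role of the asymptotic gradient in [Wit11]. Positivity of the forms corresponds to the gradient having a non-zero component in every factor.

A *height function* for a discrete group $\Gamma\le G$ is a function $h\colon X\to\mathbb R$, together with a choice of $\Lambda$ and $\kappa$, such that the following hold.

- **(H1)** A subset of $X$ is $\Gamma$-bounded if and only if $h$ is bounded above on it.
- **(H2)** For every $L$ there is an $\omega(L)$ such that $|h(x)-h(y)|\le\omega(L)$ whenever $\operatorname{dist}(x,y)\le L$.
- **(H3)** For every $L$ there is an $r(L)$ such that $h$ has a gradient chamber of radius $L$ at every point $x$ with $h(x)\ge r(L)$.

It is important that $\Lambda$ and $\kappa$ do not depend on $L$. We do not ask that $h$ be continuous or invariant. The geometric version of the Main Theorem is Theorem 2.6.2, whose first part reads as follows.

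**Theorem.** *If a discrete subgroup $\Gamma\le G$ has a height function, then $H^i(\Gamma;\mathbb Z\Gamma\otimes M)=0$ for every abelian group $M$ and every $i\ne d$.*

Section 2.1 provides a height function for $S$-arithmetic groups, and Section 2.2 adds a second function that measures distance from $o$. Sections 2.3 and 2.4 produce directions that point away from several gradient chambers at once. We follow these directions in Section 2.5 and finish the proof in Section 2.6.

### 2.1 Height

For $\alpha\in\Delta$, let $\mathbf P_\alpha\supseteq\mathbf P$ be the maximal $k$-parabolic subgroup that corresponds to $\Delta\setminus\{\alpha\}$. Let $\mathfrak u_\alpha$ be the Lie algebra of its unipotent radical. We consider the representation $V_\alpha=\bigwedge^{\dim\mathfrak u_\alpha}\operatorname{Lie}(\mathbf G)$ and a $k$-rational vector $v_\alpha$ spanning the top exterior power of $\mathfrak u_\alpha$. The group $\mathbf P_\alpha$ acts on $v_\alpha$ through a $k$-character $\chi_\alpha$.

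On $\mathbf T$, the character $\chi_\alpha$ is the sum, with multiplicities, of the positive roots that involve $\alpha$. It is thus a non-negative integral combination of simple roots in which $\alpha$ occurs. Let $n_\alpha$ be the sum of the coefficients.

Fix a scalar product $(\,,)$ on $X^*(\mathbf T)\otimes\mathbb R$ that is invariant under the relative Weyl group. The reflections in the simple roots $\alpha'\ne\alpha$ fix $\chi_\alpha$, so $(\chi_\alpha,\alpha')=0$. Since $(\chi_\alpha,\chi_\alpha)>0$, it follows that $(\chi_\alpha,\alpha)>0$. In other words, $\chi_\alpha$ is a positive multiple of a fundamental weight.

Choose a $k$-basis of $V_\alpha$ that consists of $\mathbf T$-weight vectors and contains $v_\alpha$. It defines a maximum norm $\|\cdot\|_s$ at every place $s$ of $k$, and we let $\|\cdot\|$ be the product of these norms. For $\gamma\in\mathbf G(k)$ and $g\in\mathbf G(\mathbb A)$, put
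$$
f_{\alpha,\gamma}(g)=-\frac1{n_\alpha}\log\|g^{-1}\gamma v_\alpha\|,\qquad h_{\mathbb A}(g)=\sup_{\alpha,\gamma}f_{\alpha,\gamma}(g).
$$
Almost all factors of the norm here are $1$. The function $h_{\mathbb A}$ is left invariant under $\mathbf G(k)$. By the product formula, $f_{\alpha,\gamma}$ depends only on $\alpha$ and the coset $\gamma\mathbf P_\alpha(k)$.

A compact set $K\subseteq\mathbf G(\mathbb A)$ distorts each local norm by a bounded factor and preserves almost all of them. So there is a constant $\kappa(K)$ such that, for all $\alpha$, $\gamma$ and $g$,
$$
|f_{\alpha,\gamma}(gg')-f_{\alpha,\gamma}(g)|\le\kappa(K)\qquad\text{for }g'\in K. \tag{2.1}
$$

**Lemma 2.1.1.** *There is an $\eta>0$ with the following property. Let $u\in\mathbf U(\mathbb A)$ and $a\in T^+$, and put $m=\max_\alpha n_\alpha^{-1}\log|\chi_\alpha(a)|$. Then*
$$
h_{\mathbb A}(ua)=\max_\alpha f_{\alpha,1}(ua)=m,
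$$
*and $f_{\alpha,\gamma}(ua)\le(1-\eta)m$ whenever $\gamma\notin\mathbf P_\alpha(k)$.*

*Proof.* Write $t_\alpha=\log|\alpha(a)|\ge0$ and $y_\alpha=n_\alpha^{-1}\log|\chi_\alpha(a)|\ge0$. Clearly $f_{\alpha,1}(ua)=y_\alpha$. So it suffices to prove the last inequality.

Use the Bruhat decomposition to write $\gamma=u'wb$ with $u'\in\mathbf U(k)$, with $b\in\mathbf P(k)$, and with $w\in\mathbf G(k)$ normalizing $\mathbf T$. An element of $\mathbf U$ changes a weight vector only by vectors of higher weight. Hence the component of $(ua)^{-1}\gamma v_\alpha$ of weight $w\chi_\alpha$ is
$$
(w\chi_\alpha)(a)^{-1}\,\chi_\alpha(b)\,wv_\alpha .
$$
One of its coordinates is the idele $(w\chi_\alpha)(a)^{-1}$ multiplied by an element of $k^\times$. The product formula gives
$$
f_{\alpha,\gamma}(ua)\le n_\alpha^{-1}\log|(w\chi_\alpha)(a)| .
$$

Since $\gamma\notin\mathbf P_\alpha(k)$, we have $w\chi_\alpha\ne\chi_\alpha$. The weight $\chi_\alpha$ is dominant and lies in the root lattice, so $\chi_\alpha-w\chi_\alpha$ is a non-negative integral combination of simple roots. The root $\alpha$ occurs in it, because $(\chi_\alpha-w\chi_\alpha,\chi_\alpha)>0$. Therefore
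$$
f_{\alpha,\gamma}(ua)\le y_\alpha-t_\alpha/n_\alpha . \tag{2.2}
$$

Now write $\alpha=\sum_{\alpha'}q_{\alpha\alpha'}\,\chi_{\alpha'}/n_{\alpha'}$. Pairing with $\alpha'\neq\alpha$ shows that $q_{\alpha\alpha'}\le0$. Adding up the coefficients of the simple roots on both sides shows that $\sum_{\alpha'}q_{\alpha\alpha'}=1$. Consequently
$$
m=t_\alpha+\sum_{\alpha'}q_{\alpha\alpha'}(m-y_{\alpha'})\le t_\alpha+q_{\alpha\alpha}(m-y_\alpha).
$$
Let $1/\eta$ be the largest of the numbers $n_\alpha$ and $q_{\alpha\alpha}$, $\alpha\in\Delta$. Then $\eta m\le t_\alpha/n_\alpha+m-y_\alpha$. Together with (2.2), this is the claim. ∎

By the lemma, Fact 1.2.1 and (2.1), the function $h_{\mathbb A}$ is finite, and it satisfies (2.1) as well. The next statement says that, high up, a single minimal parabolic subgroup computes it on large sets.

**Corollary 2.1.2.** *For every compact $K\subseteq\mathbf G(\mathbb A)$ there is an $r$ with the following property. If $h_{\mathbb A}(g)\ge r$, then there is a $\gamma\in\mathbf G(k)$ such that $h_{\mathbb A}=\max_\alpha f_{\alpha,\gamma}$ on $gK$.*

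*Proof.* By Fact 1.2.1 and invariance, we may assume that $g\in uaK_0$ with $u$, $a$ and $m$ as in the lemma. Put $\kappa'=\kappa(K_0\cup K_0K)$, so that $m\ge h_{\mathbb A}(g)-\kappa'$. On $gK$ we have $\max_\alpha f_{\alpha,1}\ge m-\kappa'$, whereas $f_{\alpha,\gamma}\le(1-\eta)m+\kappa'$ for $\gamma\notin\mathbf P_\alpha(k)$. So $r=\kappa'+2\kappa'/\eta$ works, with $\gamma=1$. ∎

To relate the $f_{\alpha,\gamma}$ to Busemann functions, define linear forms on $\mathbb E$ by
$$
\lambda_\alpha(v)=\frac1{n_\alpha}\sum_{s\in S}\langle\chi_\alpha,v_s\rangle .
$$

**Lemma 2.1.3.** *The forms $\lambda_\alpha$ are positive. There is a constant $\kappa_1$ such that*
$$
\big|f_{\alpha,\gamma}(g')-f_{\alpha,\gamma}(g)-\lambda_\alpha(\beta_{\gamma c_0}(go,g'o))\big|\le\kappa_1
$$
*for all $\alpha\in\Delta$, $\gamma\in\mathbf G(k)$ and $g,g'\in G$.*

*Proof.* On $\mathbf T_s$, the character $\chi_\alpha$ is the sum of the weights of $\mathfrak u_\alpha$. These are positive roots, and the highest root is among them because $\mathbf P_\alpha$ is a proper parabolic subgroup containing $\mathbf B_s$. The highest root involves every simple root. This holds for every $s\in S$, so $\lambda_\alpha$ is positive.

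For $g\in G$, put $F_\alpha(g)=-n_\alpha^{-1}\sum_{s\in S}\log\|g_s^{-1}v_\alpha\|_s$. If $g$ is replaced by $bg$ with $b\in B$, then both $F_\alpha(g)$ and $\lambda_\alpha(\beta_{c_0}(o,go))$ increase by $\lambda_\alpha(\nu(b))$. Their difference is therefore a continuous function on the compact space $B\backslash G$, and so it is bounded.

For $g\in G$, the number $f_{\alpha,\gamma}(g)$ is $F_\alpha(\gamma^{-1}g)$ plus a contribution from the places outside $S$, which does not depend on $g$. Since $\beta_{c_0}(\gamma^{-1}go,\gamma^{-1}g'o)=\beta_{\gamma c_0}(go,g'o)$, the claim follows. ∎

**Proposition 2.1.4.** *The function $h(x)=h_{\mathbb A}(g_x)$ is a height function for every $S$-arithmetic subgroup $\Gamma\le\mathbf G(k)$.*

*Proof.* We may assume that $\Gamma=\mathbf G(\mathcal O_S)$. We take $\Lambda=\{\lambda_\alpha\mid\alpha\in\Delta\}$ and $\kappa=1+\kappa_1+2L_0\max_\alpha\|\lambda_\alpha\|$.

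If $\operatorname{dist}(x,y)\le L$, then $g_x^{-1}g_y$ lies in the compact set $K=\{g\in G\mid\operatorname{dist}(o,go)\le L+2L_0\}$. So (H2) follows from (2.1). Apply Corollary 2.1.2 to this set $K$. If $h(x)\ge r$, we obtain a $\gamma$, depending on $x$ but not on $y$, with
$$
h(y)-h(x)\le\max_\alpha\big(f_{\alpha,\gamma}(g_y)-f_{\alpha,\gamma}(g_x)\big)\le\max_\alpha\lambda_\alpha(\beta_{\gamma c_0}(x,y))+\kappa .
$$
The second inequality is Lemma 2.1.3. This proves (H3).

It remains to check (H1). If $x$ ranges over a $\Gamma$-bounded set, then $g_x$ ranges over a subset of $\Gamma K\subseteq G$ for some compact $K\subseteq G$. In $\mathbf G(\mathbb A)$ this subset lies in $\mathbf G(k)(K\times K^S)$, where $h_{\mathbb A}$ is bounded.

Conversely, let $x$ range over a set on which $h$ is bounded above, and write $g_x\in\mathbf G(k)uaK_0$. By Lemma 2.1.1, the numbers $\log|\chi_\alpha(a)|$ are bounded above. Hence so are the non-negative numbers $\log|\alpha(a)|$. By the remarks after Fact 1.2.1, the elements $ua$ lie in a compact set modulo $\mathbf T(k)\mathbf U(k)$. So $(g_x,1)=\gamma\cdot(g',g'')$, with $\gamma\in\mathbf G(k)$ and with $(g',g'')$ in a fixed compact set. The second component of $\gamma$ is $g''^{-1}$, which lies in one of finitely many right cosets of $K^S$. Thus $\gamma$ lies in one of finitely many right cosets of $\Gamma$. It follows that the points $g_xo=\gamma g'o$, and with them the points $x$, form a $\Gamma$-bounded set. ∎

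### 2.2 Secondary Height

From now on $\Gamma\le G$ is any discrete group with a height function $h$. We fix $\varepsilon,A>0$ such that every $\lambda\in\Lambda$ has norm at most $A$ and satisfies $\lambda(v)\ge\varepsilon\|v\|$ on $\mathbb E^+$.

We measure distance from $o$ by a function that has gradient chambers in the same sense as $h$. Pick $\mu\in\Lambda$ and put
$$
\ell(x)=\sup_{c\in\mathcal C}\mu(\beta_c(x,o)).
$$

**Observation 2.2.1.** *The function $\ell$ is $A$-Lipschitz and satisfies*
$$
\varepsilon\operatorname{dist}(x,o)\le\ell(x)\le A\operatorname{dist}(x,o).
$$
*At every point, $-\ell$ has a gradient chamber of every radius.*

*Proof.* Each function in the supremum is $A$-Lipschitz and vanishes at $o$. For the lower bound, choose an apartment $g\Sigma_0$ that contains $x$ and $o$. After multiplying $g$ by an element of $W$, we have $g^{-1}o-g^{-1}x\in\mathbb E^+$, and we take $c=gc_0$.

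For the last claim, choose $c$ with $\mu(\beta_c(x,o))\ge\ell(x)-1$. Then, for all $y$,
$$
\ell(y)\ge\mu(\beta_c(y,o))\ge\ell(x)-1-\mu(\beta_c(x,y)). \qquad∎
$$

### 2.3 Opposite Apartments

By Observation 1.1.2, a ray eventually descends if it tends to a chamber opposite the gradient chamber. We now show that finitely many such chambers can be joined by apartments that consist entirely of such chambers.

**Lemma 2.3.1.** *Let $(c_i)$ and $(e_j)$ be finite, possibly empty, families of chambers of $X^\infty$ such that every $e_j$ is opposite every $c_i$. Then there is a chamber $e$, opposite all $c_i$ and all $e_j$, such that every chamber of every $\Sigma(e_j,e)^\infty$ is opposite every $c_i$.*

*Proof.* A chamber of $X^\infty$ is a tuple of chambers, one for each place, and opposition is checked place by place. So we may work at a single place $s$.

Write $c_i=f_ic_0$ and $e_j=g_jc_0$. We look for $e$ in the form $gc_0$. By Fact 1.1.3, the first requirement is that $g$ lie in the non-empty Zariski open sets $f_i\mathbf\Omega_s$ and $g_j\mathbf\Omega_s$.

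Let $u_j\colon g_j\mathbf\Omega_s\to\mathbf U_s$ be the surjective $k_s$-morphism determined by $g\in g_ju_j(g)w_0\mathbf B_s$. The apartment containing $e_j$ and $gc_0$ has the chambers $g_ju_j(g)wc_0$. So the second requirement is that, for all $i$, $j$ and $w$, the element $u_j(g)$ lie in the Zariski open set
$$
\mathbf O_{ijw}=\{u\in\mathbf U_s\mid f_i^{-1}g_juw\in\mathbf\Omega_s\}.
$$

We claim that this set is non-empty. If a panel belongs to a chamber opposite $c_i$, then all but one of the chambers containing it are opposite $c_i$. By thickness, there is therefore a gallery of any prescribed type that starts at $e_j$, does not stutter, and consists of chambers opposite $c_i$. Take the type to be a reduced word for $w$. The last chamber then has Weyl distance $w$ from $e_j$. Hence it is $g_juwc_0$ for some $u\in\mathbf U_s(k_s)$, and this $u$ lies in $\mathbf O_{ijw}$.

We have imposed finitely many non-empty Zariski open conditions on $g$. Since $\mathbf G$ is irreducible and $\mathbf G(k_s)$ is dense, some $g\in\mathbf G(k_s)$ satisfies all of them. ∎

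Compactness makes the lemma uniform.

**Proposition 2.3.2.** *For all $N$ and $Q$ there is a $Q'$ with the following property. Let $x\in X$, and let $(c_i)$ and $(e_j)$ be families of at most $N$ chambers each, such that every $e_j$ is $Q$-opposite every $c_i$ at $x$. Then there is a chamber $e$, opposite all $e_j$, such that $e$ and all chambers of all $\Sigma(e_j,e)^\infty$ are $Q'$-opposite every $c_i$ at $x$.*

*Proof.* Applying $g_x^{-1}$, and changing $Q$ and $Q'$ by $L_0$, we may assume that $x=o$. We may also fix the sizes of the two families. By Observation 1.1.4, the configurations $((c_i),(e_j))$ that satisfy the hypothesis then form a compact subset $\mathcal K$ of a power of $\mathcal C$.

For $e\in\mathcal C$ and $n\in\mathbb N$, let $\mathcal K(e,n)\subseteq\mathcal K$ be the set of configurations satisfying two conditions:

- all pairs $(e_j,e)$ lie in $\mathrm{Op}$;
- all pairs $(c_i,e)$ and $(c_i,\pi_w(e_j,e))$ lie in $\mathrm{Op}$, and $\theta<n$ on them.

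These sets are open in $\mathcal K$ by Observation 1.1.4, and they cover $\mathcal K$ by Lemma 2.3.1. Let $Q'$ be the largest $n$ that occurs in a finite subcover. ∎

### 2.4 Descending Directions

The following case of the Solomon–Tits argument is the only connectivity statement we need. It is the reason why the construction stops at the $(d-1)$-skeleton.

**Observation 2.4.1.** *A non-empty finite union of apartments of $X^\infty$ that have a chamber $e$ in common is $(d-2)$-connected.*

*Proof.* Let $\xi$ be an interior point of $e$. In each apartment, the antipode of $\xi$ is an interior point of a chamber. So the $(d-2)$-skeleton of the union has distance less than $\pi$ from $\xi$. Since $X^\infty$ is CAT(1), geodesics contract this skeleton to $\xi$, and they stay in the given apartments. ∎

**Proposition 2.4.2.** *There is a constant $Q$ with the following property. Suppose that every vertex $v$ of $X$ is assigned a set $\mathcal N(v)$ of at most two chambers of $X^\infty$. Then there is a continuous map $\zeta\colon Y\to X^\infty$ such that, for every $x\in Y$ and every vertex $v$ of the carrier of $x$, the point $\zeta(x)$ lies in a chamber that is $Q$-opposite at $x$ to every chamber in $\mathcal N(v)$.*

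Here $X^\infty$ carries the Tits metric. We stress that $Q$ does not depend on the assignment $\mathcal N$.

*Proof.* For a simplex $\sigma$, let $\mathcal N^*(\sigma)$ be the union of the sets $\mathcal N(v)$ over all vertices $v$ of the closed star of $\sigma$. Its size is bounded in terms of $X$ alone. If $\tau$ is a face of $\sigma$, then $\mathcal N^*(\tau)\supseteq\mathcal N^*(\sigma)$.

By induction on $n\le d-1$, we define $\zeta$ on the $n$-skeleton, together with constants $N_n$ and $Q_n$ that are independent of $\mathcal N$, such that the following holds.

> For every $n$-simplex $\sigma$, the image $\zeta(\sigma)$ is covered by a set $\mathcal E(\sigma)$ of at most $N_n$ chambers. Each of them is $Q_n$-opposite every chamber of $\mathcal N^*(\sigma)$ at every point of $\sigma$.

For a vertex $v$, apply Proposition 2.3.2 with $(c_i)=\mathcal N^*(v)$ and with the empty family $(e_j)$. Put $\mathcal E(v)=\{e\}$ and let $\zeta(v)$ be any point of $e$.

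Now let $\sigma$ have dimension $n$ with $1\le n\le d-1$, and fix $x\in\sigma$. Let $(e_j)$ be the union of the sets $\mathcal E(\tau)$ over the facets $\tau$ of $\sigma$. This family has at most $(n+1)N_{n-1}$ members, and each of them is $(Q_{n-1}+1)$-opposite every chamber of $\mathcal N^*(\sigma)$ at $x$. Proposition 2.3.2 provides a constant $Q'$ and a chamber $e$.

Let $\mathcal E(\sigma)$ be the set of chambers of $\bigcup_j\Sigma(e_j,e)^\infty$. This union contains $\zeta(\partial\sigma)$, and $\partial\sigma$ is a sphere of dimension $n-1\le d-2$. By Observation 2.4.1, the map $\zeta|_{\partial\sigma}$ extends to a map from $\sigma$ into the union. The inductive claim holds with $N_n=|W|(n+1)N_{n-1}$ and $Q_n=Q'+1$.

Finally, let $Q$ be the largest of the $Q_n$. ∎

### 2.5 Moving Down and Out

We now follow $\zeta$ for a fixed time that is long compared with $Q$.

**Proposition 2.5.1.** *There are a cellular map $\varphi\colon Y\to Y$ and constants $L$ and $r_0$ such that, for all $x\in Y$,*

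1. $\operatorname{dist}(x,\varphi(x))\le L+1$,
2. $h(\varphi(x))\le\max\{h(x)-1,\,r_0\}$, *and*
3. $\ell(\varphi(x))\ge\ell(x)+1$.

*Proof.* The order of the choices matters. First take $Q$ from Proposition 2.4.2. Put $A'=\max\{A,\omega(1)\}$, and choose $L$ such that
$$
\varepsilon L\ge A(2Q+2)+\kappa+A'+1 .
$$
Next let $r=r(L+2)$ be as in (H3). For a vertex $v$, let $\mathcal N(v)$ consist of a gradient chamber for $-\ell$ at $v$ and, if $h(v)\ge r$, a gradient chamber for $h$ at $v$. Both are taken of radius $L+2$. Let $\zeta$ be the map that Proposition 2.4.2 provides for this assignment.

Let $\Phi(x)$ be the point of the ray $[x,\zeta(x))$ at distance $L$ from $x$. The map $\Phi\colon Y\to X$ is continuous. Let $\varphi$ be a simplicial approximation of $\Phi$, defined on some subdivision of $Y$ [Mun84, Theorem 16.5]. Then $\varphi$ is cellular for the original triangulation, so it takes values in $Y$. Moreover, $\varphi(x)$ lies in the carrier of $\Phi(x)$ and hence within distance $1$ of $\Phi(x)$. This gives (1).

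Let $v$ be a vertex of the carrier of $x$. Then $\operatorname{dist}(v,\varphi(x))\le L+2$. Let $f$ be either $-\ell$ or, if $h(v)\ge r$, the function $h$. Let $c\in\mathcal N(v)$ be the corresponding gradient chamber. By Observation 1.1.2, the vector
$$
\beta_c(v,\varphi(x))=\beta_c(v,x)+\beta_c(x,\Phi(x))+\beta_c(\Phi(x),\varphi(x))
$$
is within $2Q+2$ of $-Lu$ for some unit vector $u\in\mathbb E^+$. Therefore
$$
f(\varphi(x))-f(v)\le-\varepsilon L+A(2Q+2)+\kappa\le-A'-1 .
$$
Since $f(v)\le f(x)+A'$, we get $f(\varphi(x))\le f(x)-1$. This proves (3), and it proves (2) when $h(v)\ge r$. When $h(v)<r$, we have $h(\varphi(x))\le r+\omega(L+2)$, and we take this number as $r_0$. ∎

**Observation 2.5.2.** *There are a cellular homotopy $\Theta\colon Y\times[0,1]\to X$ from the inclusion to $\varphi$ and a constant $L_1$ such that $\operatorname{dist}(x,\Theta(x,t))\le L_1$ for all $x$ and $t$.*

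*Proof.* We use induction over the skeleta of $Y$. Let $\sigma$ be an $n$-simplex. The map is already defined on the boundary of $\sigma\times[0,1]$. There it takes values in the $n$-skeleton, and in a ball of uniformly bounded radius around a point of $\sigma$. Balls are contractible, so the map extends to $\sigma\times[0,1]$ within that ball. Now apply cellular approximation, relative to the boundary, inside the subcomplex formed by the closed simplices that meet the ball. ∎

For $E\subseteq Y$ and $j\ge0$, the *$j$-th trace* of $E$ is
$$
\operatorname{tr}_j(E)=\Theta(\varphi^j(E)\times[0,1]).
$$
Traces stay at bounded height and move off to infinity.

**Lemma 2.5.3.**

1. *For every $r$ there is an $r'\ge r$ such that $\operatorname{tr}_j(Y\cap X_r)\subseteq X_{r'}$ for all $j$.*
2. *On $\operatorname{tr}_j(E)$ we have $\ell\ge\inf_E\ell+j-AL_1$.*
3. *A given simplex of $X$ meets $\operatorname{tr}_j(\sigma)$ for only finitely many pairs $(\sigma,j)$, where $\sigma$ is a simplex of $Y$.*

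*Proof.* By (H1), the function $h$ is bounded above on $X_r$. By Proposition 2.5.1 (2), it is then bounded above on $\bigcup_j\varphi^j(Y\cap X_r)$. By (H1) again, this set is $\Gamma$-bounded, and hence so is its $L_1$-neighborhood. This proves (1). Statement (2) follows from Proposition 2.5.1 (3), because $\ell$ is $A$-Lipschitz. It implies (3), since $\ell\ge\varepsilon\operatorname{dist}(\,\cdot\,,o)$ and $X$ is locally finite. ∎

### 2.6 Proof of the Main Theorem

With a suitable sign convention, the homotopy $\Theta$ induces maps $\Theta_*\colon C_i(X)\to C_{i+1}(X)$ for $i\le d-1$ that satisfy
$$
\partial\Theta_*+\Theta_*\partial=1-\varphi_* .
$$
Every simplex that occurs in $\Theta_*\varphi_*^j\sigma$ or in $\varphi_*^j\sigma$ is contained in $\operatorname{tr}_j(\sigma)$.

Let $M$ be an abelian group. For $0\le i\le d-1$, a cochain $z\in\hat C^{i+1}(M)$ and an oriented $i$-simplex $\sigma$, put
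$$
(\Psi z)(\sigma)=\sum_{j\ge0}z(\Theta_*\varphi_*^j\sigma).
$$
On $\hat C^0(M)$ we set $\Psi=0$.

**Lemma 2.6.1.** *The sum is finite and defines a map $\Psi\colon\hat C^{i+1}(M)\to\hat C^i(M)$ with the following properties.*

1. *$\delta\Psi+\Psi\delta=1$ on $\hat C^i(M)$ for $i\le d-1$.*
2. *If $z$ has finite support, then so has $\Psi z$.*
3. *If $r$ and $r'$ are as in Lemma 2.5.3 and $z$ vanishes on $X_{r'}$, then $\Psi z$ vanishes on $X_r$.*

*Proof.* Let $\sigma$ range over the $i$-simplices of $X_r$. All the chains $\Theta_*\varphi^j_*\sigma$ lie in $X_{r'}$, where $z$ has finite support. By Lemma 2.5.3 (3), only finitely many pairs $(\sigma,j)$ give a non-zero term. So $\Psi z$ is defined and lies in $\hat C^i(M)$. The same argument proves (2) and (3).

Let $z\in\hat C^i(M)$ with $i\le d-1$, and let $\sigma$ be an $i$-simplex. For all sufficiently large $n$,
$$
(\delta\Psi z+\Psi\delta z)(\sigma)=\sum_{j<n}z\big((1-\varphi_*)\varphi_*^j\sigma\big)=z(\sigma)-z(\varphi_*^n\sigma).
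$$
The last term vanishes for large $n$, again by Lemma 2.5.3 (1) and (3). ∎

**Theorem 2.6.2.** *Let $\Gamma\le G$ be a discrete subgroup that has a height function. Let $M$ be a module over a commutative ring $R$, and put $D_M=H^d(\Gamma;\mathbb Z\Gamma\otimes M)$.*

1. *$H^i(\Gamma;\mathbb Z\Gamma\otimes M)=0$ for $i\ne d$.*
2. *As an $R$-module, $D_M$ is isomorphic to a direct summand of $\hat C^d(M)$.*
3. *The natural map $H_c^d(X;M)\to D_M$ is injective.*
4. *The natural map $D_M\to\varprojlim_r H^d_c(X_r;M)$ is an isomorphism.*

*Proof.* By Lemma 1.3.1 we may compute in $\hat C^*(M)$. This complex vanishes above degree $d$, and it is exact below degree $d$ by Lemma 2.6.1 (1). This proves (1).

Applying $\delta$ to Lemma 2.6.1 (1) gives $\delta\Psi\delta=\delta$ on $\hat C^{d-1}(M)$. So $\delta\Psi$ is an $R$-linear projection of $\hat C^d(M)$ onto the coboundaries, and its kernel is isomorphic to $D_M$. This proves (2).

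If a finitely supported $d$-cochain $z$ is a coboundary in $\hat C^*(M)$, then $z=\delta\Psi z$. Since $\Psi z$ is finitely supported, (3) follows.

For (4), let $z\in C^{d-1}_c(X_{r'};M)$ be a cocycle, and let $\tilde z$ be its extension by zero to $X$. Then $\delta\tilde z$ vanishes on $X_{r'}$, so $\Psi\delta\tilde z$ vanishes on $X_r$. Hence $z$ agrees with $\delta\Psi\tilde z$ on $X_r$. This shows that the restriction $H^{d-1}_c(X_{r'};M)\to H^{d-1}_c(X_r;M)$ is zero, and therefore $\varprojlim^1H_c^{d-1}(X_r;M)=0$. The restriction maps between the complexes $C_c^*(X_r;M)$ are surjective. So there is an exact sequence [Wei94, Theorem 3.5.8]
$$
0\to{\varprojlim}^1H_c^{d-1}(X_r;M)\to H^d(\hat C^*(M))\to\varprojlim H_c^d(X_r;M)\to0,
$$
and (4) follows. ∎

It remains to return to arithmetic groups.

*Proof of the Main Theorem.* By Proposition 2.1.4, Theorem 2.6.2 applies to $\Gamma$. A free $R\Gamma$-module has the form $\mathbb Z\Gamma\otimes M$ with $M$ a free $R$-module. This gives the first statement.

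The module $\hat C^d(R)$ is a product of free $R$-modules. Over a Noetherian ring such a product is flat [Cha60]; for $\mathbb Z$ or $\mathbb Z[1/p]$ this just says that it is torsion-free. Hence the direct summand $D$ is flat. Every $g\in\mathbf G(k)$ commensurates $\Gamma$, so it takes $\Gamma$-bounded sets to $\Gamma$-bounded sets. Therefore $\mathbf G(k)$ acts on the complex $\hat C^*(R)$, and thus on $D$. By Lemma 1.3.1 this action extends that of $\Gamma$. This is the second statement.

The third statement consists of parts (3) and (4) of Theorem 2.6.2. The maps $H^d_c(X;R)\to H^d_c(X_r;R)$ are surjective, because $d$ is the top dimension. So $D$ is the completion of $H^d_c(X;R)$ with respect to their kernels. Any two exhaustions by $\Gamma$-cocompact subcomplexes are cofinal in each other, so the choice of exhaustion does not matter.

Finally, suppose that the orders of the finite subgroups of $\Gamma$ are invertible in $R$. Then $C_*(X;R)$ is a projective resolution of $R$ of length $d$, so $\operatorname{cd}_R\Gamma\le d$. The group $\Gamma$ is of type $F_{d-1}$ by [BKW13], and hence of type $FP_{d-1}$ over $R$. Thus it is an $R$-semiduality group of dimension $d$. ∎

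If all torsion elements of $\Gamma$ have $p$-power order, then its finite subgroups are $p$-groups. Taking $R=\mathbb Z[1/p]$ gives the conjecture of Studenmund and Wortman.

## Appendix A. Duality for Arbitrary Coefficients

Let $\Gamma$ and $R$ be as in the Main Theorem, and assume that the orders of the finite subgroups of $\Gamma$ are invertible in $R$. We regard $D_r=H^d_c(X_r;R)$ as a right $R\Gamma$-module. For a left $R\Gamma$-module $F$, we define the *completed tensor product*
$$
D\mathbin{\hat\otimes}F=\varprojlim_r\,(D_r\otimes_{R\Gamma}F).
$$

*Proof of the Duality Theorem.* The modules $C_n(X_r;R)$ are finitely generated and projective. So there is a natural isomorphism
$$
\operatorname{Hom}_{R\Gamma}(C_*(X_r;R),F)\cong C_c^*(X_r;R)\otimes_{R\Gamma}F,
$$
and the cohomology of this complex in degree $d$ is $D_r\otimes_{R\Gamma}F$. Restriction from $X$ to the $X_r$ therefore gives a map $H^d(\Gamma;F)\to D\mathbin{\hat\otimes}F$ that is natural in $F$. For free $F$ it is an isomorphism, by Theorem 2.6.2 (4).

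Now let $F_*\to V$ be a free resolution, and consider the double complex
$$
\operatorname{Hom}_{R\Gamma}(C_n(X;R),F_m),\qquad 0\le n\le d,\quad m\ge0,
$$
with total cohomological degree $n-m$. Since $n$ is bounded, both of its spectral sequences converge.

The modules $C_n(X;R)$ are projective, so taking homology in $m$ leaves only $\operatorname{Hom}_{R\Gamma}(C_*(X;R),V)$, at $m=0$. The total complex therefore computes $H^*(\Gamma;V)$. By the Main Theorem, taking cohomology in $n$ leaves only $D\mathbin{\hat\otimes}F_*$, at $n=d$. Comparing the two answers in total degree $d-i$ gives the isomorphism. ∎

For a finitely generated free module $F$ we have $D\mathbin{\hat\otimes}F=D\otimes_{R\Gamma}F$. Suppose that $F_{i-1}$, $F_i$ and $F_{i+1}$ are finitely generated. Since $D$ is flat over $R$, the theorem then takes the classical form $H^{d-i}(\Gamma;V)\cong H_i(\Gamma;D\otimes_RV)$, in agreement with [SW18, Proposition 1].

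## Appendix B. Connectivity at Infinity

Let $\Gamma$ be as in the Main Theorem and assume that $d\ge2$. The map $\varphi$ can be used to move discs as well as chains.

**Lemma B.1.** *For every $r$ there is an $r''\ge r$ with the following property. Let $0\le i\le d-2$, and let $u$ be a map from the $i$-sphere to the $i$-skeleton of $X_r$. Then $u$ extends to a map from the $(i+1)$-disc to $Y\cap X_{r''}$ on whose image $\ell\ge\min(\ell\circ u)-AL_1$.*

*Proof.* Let $r'$ be as in Lemma 2.5.3. Choose $r''\ge r'$ such that $X_{r''}$ contains all points of height at most $r_0$.

Since $X$ is contractible, $u$ extends to a map $\bar u$ from the disc to $Y$. The function $h$ is bounded above on the image of $\bar u$. By Proposition 2.5.1, for large $n$ the image of $\varphi^n\bar u$ has height at most $r_0$ and satisfies $\ell\ge n\ge\min(\ell\circ u)$.

The homotopies $\Theta(\varphi^ju(\cdot),\cdot)$, for $0\le j<n$, connect $u$ to $\varphi^nu$. They take values in the $(i+1)$-skeleton, and hence in $Y$. By Lemma 2.5.3, they stay in $X_{r'}$ and satisfy the required bound on $\ell$. Together with $\varphi^n\bar u$ they form the desired disc. ∎

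Combined with Brown's criterion [Bro87], the lemma also recovers the fact that $\Gamma$ is of type $F_{d-1}$.

Let $E$ be the $(d-1)$-skeleton of the universal cover of a $K(\Gamma,1)$ complex with finite $(d-1)$-skeleton. The group $\Gamma$ is *$(d-2)$-connected at infinity* if, for every compact $K\subseteq E$, there is a compact $K'\supseteq K$ such that all spheres of dimension at most $d-2$ in $E\setminus K'$ are null-homotopic in $E\setminus K$. This does not depend on the choice of $E$; see [Geo08, Chapters 16 and 17].

*Proof of the Corollary.* Choose an equivariant cellular map $f\colon E\to Y$. It is proper, and its image lies in some $X_r$. Let $r''$ be as in Lemma B.1.

We measure distances in $E$ by pulling back the metric of $X$ along $f$. Then the bounded subsets of $E$ are the relatively compact ones. The complex $E$ is $(d-2)$-connected and cocompact. So spheres of dimension at most $d-2$ and of bounded diameter in $E$ bound discs of bounded diameter.

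Using this and induction over skeleta, we construct two maps. The first is a map $f'\colon Y\cap X_{r''}\to E$ such that $ff'$ has bounded distance from the inclusion. The second is a homotopy in $E$, with uniformly bounded tracks, from the inclusion of the $(d-2)$-skeleton of $E$ to the restriction of $f'f$.

Let $u$ be an $i$-sphere in $E$, with $i\le d-2$, on which $\ell\circ f\ge t$. A homotopy with bounded tracks moves it into the $i$-skeleton, and we keep the name $u$. A second such homotopy moves it to $f'fu$. Lemma B.1 fills $fu$ by a disc in $Y\cap X_{r''}$, and the image of that disc under $f'$ fills $f'fu$.

Throughout this null-homotopy we have $\ell\circ f\ge t-C$, for a constant $C$ that depends on neither $u$ nor $t$. Since $\ell\circ f$ is proper, $\Gamma$ is $(d-2)$-connected at infinity. The last assertion of the Corollary follows because $\Gamma$ is finitely presented only if $d\ge3$ [BW07]. ∎
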